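\documentclass[11pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title{A Division Algebra with an Infinite Tensor Square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a complex division algebra $D$ for which the algebraic tensor product $D\otimes D$ is properly infinite, and so has elements with $ab=1\neq ba$. Over every field of characteristic zero we obtain a division algebra whose tensor square is not stably finite. It follows that a division algebra need not be approximable by matrices in the rank metric, nor embeddable in the algebra of operators affiliated with a finite von Neumann algebra.
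\end{abstract}

\maketitle

\section{Introduction}
\noindent
A unital algebra $A$ is called \textit{finite} if $ab=1$ implies $ba=1$ for $a,b\in A$, and \textit{stably finite} if all the matrix algebras $M_n(A)$ are finite. At the opposite extreme, a non-zero unital algebra is \textit{properly infinite} if it has elements $a_1,a_2,b_1,b_2$ with $a_ib_j=\delta_{ij}1$.

These notions do not behave well under analytic constructions. Laustsen and White \cite{LW}, answering questions of Choi, showed that a stably finite pre-C*-algebra can have an infinite completion. In 2026 Ozawa \cite{Oz} proved that the spatial tensor product of two stably finite C*-algebras can be infinite, and the counterexample to Kaplansky's quasitrace conjecture \cite{OAI} gives simple C*-algebras with this property. By the theorem of Laustsen and White, however, the infiniteness of a completion does not by itself tell us anything about the algebra that was completed. So one may ask whether a tensor product can destroy finiteness without any completion. The strongest test is provided by division algebras, for which stable finiteness is just linear algebra. To the best of our knowledge, the following questions have been open.
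\begin{enumerate}
\item \label{q1} Must the tensor product of two division algebras over a field be finite, or stably finite?
\item \label{q2} Is every complex division algebra linear sofic?
\end{enumerate}
The finiteness of algebraic tensor products was studied by Montgomery \cite{Mo}. The earlier result closest to Question \eqref{q1} that we know is due to Rowen and Saltman \cite{RS}, who showed that a tensor product of division algebras over an algebraically closed field can have zero divisors.

Question \eqref{q2} is a version of the Connes embedding problem with the rank in place of the trace. A \textit{rank ultraproduct} is the quotient of a product $\prod_i M_{m_i}(\C)$ by the ideal of families $(x_i)$ such that $\rk(x_i)/m_i\to0$ along a fixed ultrafilter. Following Arzhantseva and P\u{a}unescu \cite{AP}, an algebra is \textit{linear sofic} if it embeds in a rank ultraproduct. Such algebras are stably finite. Greenfeld has shown that the converse fails, but we know of no earlier counterexample which is a division algebra.

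Both questions have negative answers, as the next two results show.

\begin{theorem}\label{main}
Let $k$ be a field of characteristic zero. There are a division algebra $D$ with centre $k$ and a number $q\in\N$ such that $M_q(D\otimes_kD)$ and $M_q(D\otimes_kD^{\op})$ are properly infinite. If $k$ is not algebraic over $\Q$, for instance if $k=\R$ or $k=\C$, then one can take $q=1$.
\end{theorem}

\begin{corollary}\label{sofic}
There is a finitely generated unital subalgebra of a complex division algebra which has no unital homomorphism into a rank ultraproduct, and none into the algebra of operators affiliated with a non-zero finite von Neumann algebra.
\end{corollary}

In particular, the method by which stable finiteness is established in \cite{LW}, namely embedding in a finite von Neumann algebra, does not reach all division algebras even when unbounded operators are allowed. Our proof uses inner products at two points, and it leaves Question~\eqref{q1} open in positive characteristic.

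\section{Preliminaries}
\noindent
Algebras are unital, and $k$ denotes a field. We shall obtain division algebras from rank functions, by means of Malcolmson's form of a theorem of Cohn \cite{Ma} (see also \cite[Chapter 7]{Sc}).

\begin{theorem}\label{malcolmson}
Let $A$ be a $k$-algebra, and let $d$ be a function from the isomorphism classes of finitely presented left $A$-modules to $\N_0$. Suppose that $d(A)=1$, that $d$ is additive on direct sums, and that
$$d(N_3)\leq d(N_2)\leq d(N_1)+d(N_3)$$
for each exact sequence $N_1\to N_2\to N_3\to0$. Then there is a homomorphism from $A$ to a division $k$-algebra $D$ such that $d(N)=\dim_D(D\otimes_AN)$ for every finitely presented $N$.
\end{theorem}

Here $k$ is central in $D$ because $D$ may be taken to be generated, as a division ring, by the image of $A$. The next lemma uses Higman's linearization trick to restate the theorem in terms of a vector space alone. Matrices without rows or without columns count as zero matrices.

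\begin{lemma}\label{linear}
Let $V\neq0$ be a finite-dimensional vector space over $k$. Suppose that each matrix $x$ with entries in $V$ is assigned a number $\rho(x)\in\N_0$, in such a way that:
\begin{enumerate}
\item[\rm(R1)] $\rho(\lambda x\mu)\leq\rho(x)$ for all matrices $\lambda,\mu$ over $k$ of compatible sizes;
\item[\rm(R2)] deleting a row or a column lowers $\rho$ by at most $1$;
\item[\rm(R3)] $\rho\left(\begin{smallmatrix}x&0\\0&y\end{smallmatrix}\right)\leq\rho(x)+\rho(y)\leq\rho\left(\begin{smallmatrix}x&0\\z&y\end{smallmatrix}\right)$ for all $x,y,z$ of compatible sizes;
\item[\rm(R4)] $\rho$ vanishes on zero matrices, and $\rho(v)=1$ for each $v\in V\setminus\{0\}$.
\end{enumerate}
Then there are a division $k$-algebra $D$ and a linear map $\theta\colon V\to D$ such that $\rk\theta(x)=\rho(x)$ for every matrix $x$ over $V$.
\end{lemma}

\begin{proof}
Choose a basis to identify $V$ with the space of elements of degree at most $1$ in a free algebra $A$ on $\dim V-1$ letters. By (R1), $\rho$ is unchanged by invertible scalar row and column operations, and by adjoining a row in the $k$-span of the existing rows.

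We first show that, if $x$ is a matrix over $V$ with $m$ columns, and $y\in V^m$ lies in the left $A$-module generated by the rows of $x$, then
\begin{equation}\label{consequence}
\rho\begin{pmatrix}x\\y\end{pmatrix}=\rho(x).
\end{equation}
We use induction on $m$. Suppose that the $k$-span of the rows of $x$ contains no non-zero element of $k^m$. Then a basis $x_1,\dots,x_l$ of this span has linearly independent parts of degree one. Hence $\sum c_ix_i$ has degree $1+\max_i\deg c_i$ whenever $c_1,\dots,c_l\in A$ are not all zero. So $y$ belongs to the $k$-span, and \eqref{consequence} holds. Otherwise, scalar operations reduce us to the case where $x=\left(\begin{smallmatrix}1&0\\ *&x'\end{smallmatrix}\right)$ and $y=(*\ \ y')$. Now $y'$ lies in the module generated by the rows of $x'$, so (R2)--(R4) and the induction hypothesis give
$$\rho\begin{pmatrix}x\\y\end{pmatrix}\leq1+\rho\begin{pmatrix}x'\\y'\end{pmatrix}=1+\rho(x')\leq\rho(x).$$
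The reverse inequality follows from (R1).

Call a finite presentation of a left $A$-module $N$ \textit{linear} if its matrix of relations $x$ has entries in $V$. Any finite presentation can be made linear by introducing, for each generator $v$, new generators for the elements $wv$, where $w$ ranges over the words up to a suitable length. For a linear presentation with $m$ generators, put $d(N)=m-\rho(x)$. This is non-negative by (R2) and (R4).

Adjoining a new generator which is defined by a linear expression in the old ones replaces $x$ by a matrix $\left(\begin{smallmatrix}x&0\\ *&1\end{smallmatrix}\right)$, and by (R2)--(R4) this leaves $m-\rho(x)$ unchanged. Consider two linear presentations of $N$, with generators $(v_i)$ and $(v'_i)$. For large $j$, steps of this kind turn each of them into a presentation on the family of all $wv_i$ and $wv_i'$, where $w$ has length at most $j$. The rows of the two resulting matrices generate the same module, so by \eqref{consequence} these matrices have the same value of $\rho$. Thus $d(N)$ is well defined.

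Clearly $d(A)=1$, and $d$ is additive by (R3). Let $N_1\to N_2\to N_3\to0$ be exact, and let $x_1$ be the matrix of a linear presentation of $N_1$ with $m_1$ generators. By the steps above, $N_2$ has a linear presentation whose first $m_1$ generators are the images of these. Write its matrix as $(z\ \ x_3)$, where $z$ has $m_1$ columns. Then $x_3$ presents $N_3$, and $x_2=\left(\begin{smallmatrix}x_1&0\\z&x_3\end{smallmatrix}\right)$ presents $N_2$. The inequalities
$$\rho(x_1)+\rho(x_3)\leq\rho(x_2)\leq m_1+\rho(x_3)$$
say that $d(N_3)\leq d(N_2)\leq d(N_1)+d(N_3)$. Let $\theta\colon A\to D$ be given by Theorem \ref{malcolmson}. Taking $N$ to be the module presented by $x$, we obtain $m-\rk\theta(x)=m-\rho(x)$.
\end{proof}

Free products allow us to put several division algebras inside a single one.

\begin{lemma}\label{cohn}
Any finitely many division $k$-algebras embed, as $k$-algebras, in a common division algebra with centre $k$.
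\end{lemma}

\begin{proof}
By a theorem of Cohn \cite[Section 5.3]{Co}, the free product over $k$ of two division $k$-algebras embeds in a division $k$-algebra. So the given algebras lie in one division $k$-algebra $D^{(0)}$. For $i\in\N_0$, embed $D^{(i)}*_kk(x)$ in a division $k$-algebra $D^{(i+1)}$. No element of $D^{(i)}\setminus k$ commutes with $x$, so the union of this chain has centre $k$.
\end{proof}

Next we recall a simple case of the Harder--Narasimhan filtration. Let $n\in\N$ and $t>0$, let $M$ be a finite-dimensional vector space, and let $F$ be a subspace of $M^n=k^n\otimes M$. For a subspace $N$ of $M$ we write $F_N=F\cap N^n$, and we identify $F/F_N$ with the image of $F$ in $(M/N)^n$. We call $F$
\begin{itemize}
\item \textit{$t$-thin over $M$} if $\dim F_N\leq t\dim N$ for every subspace $N$ of $M$;
\item \textit{$t$-thick over $M$} if $\dim F/F_N>t\dim M/N$ for every proper subspace $N$ of $M$.
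\end{itemize}
We omit $t$ when it is understood. A linear surjection $M\to M'$ carries a thick space over $M$ to a thick space over $M'$. If $F$ is thin over $M$, then every subspace of $F_N$ is thin over $N$. A space can be both thick and thin over $M$ only if $M=0$.

\begin{lemma}\label{HN}
{\rm(i)} If $F_i$ is thin over $M_i$ for $i=1,2$, then $F_1\oplus F_2$ is thin over $M_1\oplus M_2$.

{\rm(ii)} For each subspace $F$ of $M^n$, there is a subspace $N$ of $M$ such that $F_N$ is thick over $N$ and $F/F_N$ is thin over $M/N$.
\end{lemma}

\begin{proof}
(i) Given $N\subset M_1\oplus M_2$, let $N_1=N\cap M_1$, and let $N_2$ be the projection of $N$ to $M_2$. The second coordinate projection maps $(F_1\oplus F_2)_N$ into $(F_2)_{N_2}$ with kernel $(F_1)_{N_1}$, and $\dim N_1+\dim N_2=\dim N$.

(ii) Among the subspaces which maximize $\dim F_N-t\dim N$, take $N$ of least dimension. Comparison with the proper subspaces of $N$ gives the first assertion, and comparison with the subspaces containing $N$ gives the second.
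\end{proof}

Over $\C$, thickness can be seen in a suitable inner product. This is an instance of the method of Kempf and Ness \cite{KN}, and we include the proof. We write $\Tr$ for the usual trace and $\tr$ for the normalized one.

\begin{lemma}\label{scaling}
Let $F\subset\C^n\otimes M$ be $t$-thick over $M\neq0$, and fix any inner product on $\C^n$. Then there is an inner product on $M$ for which the orthogonal projection $P$ onto $F$ satisfies $(\Tr\otimes\mathrm{id})(P)\geq t1_M$.
\end{lemma}

\begin{proof}
Start with any inner product on $M$, put $m=\dim M$, and let $J\colon F\to\C^n\otimes M$ be the inclusion. For operators $h\geq1$ on $M$, define
$$\Phi(h)=\log\det\bigl(J^*(1\otimes h)J\bigr)-t\log\det h.$$
Put $d_0=0$ and $d_j=\lfloor tj\rfloor+1$ for $1\leq j\leq m$. If $\pi$ is an orthogonal projection of rank $j\geq1$ on $M$, then $(1\otimes\pi)J$ has rank at least $d_j$. By compactness there is $c>0$, independent of $j$ and $\pi$, such that the $d_j$ largest eigenvalues of $J^*(1\otimes\pi)J$ are at least $c$.

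Let $h$ have eigenvalues $h_1\geq\dots\geq h_m\geq1$, and put $h_{m+1}=1$. Since $h\geq h_j\pi$ for some $\pi$ of rank $j$, the $d_j$ largest eigenvalues of $J^*(1\otimes h)J$ are at least $ch_j$. All its eigenvalues are at least $1$. Hence
\begin{align*}
\Phi(h)-d_m\log c&\geq\sum_{j=1}^m(d_j-d_{j-1}-t)\log h_j\\
&=\sum_{j=1}^m(d_j-tj)\log\frac{h_j}{h_{j+1}}\geq\min_{1\leq j\leq m}(d_j-tj)\,\log h_1.
\end{align*}
It follows that $\Phi$ attains its minimum, say at $h$. For $y\geq0$, the derivative of the function $\epsilon\mapsto\Phi(h^{1/2}(1+\epsilon y)h^{1/2})$ at $0$ is therefore non-negative. It equals $\Tr(P'(1\otimes y))-t\Tr y$, where $P'$ is the orthogonal projection onto $(1\otimes h^{1/2})F$. So $(\Tr\otimes\mathrm{id})(P')\geq t1_M$, and the inner product obtained by pulling back along $h^{1/2}$ has the required property.
\end{proof}

Finally, we fix some rational matrices. We use the following result of Lubotzky, Phillips and Sarnak \cite{LPS}.

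\begin{theorem}\label{lps}
Let $p\equiv1\pmod4$ be prime. For every sufficiently large prime $n\equiv1\pmod{4p}$, the group $\mathrm{PSL}_2(\mathbb F_n)$ has a symmetric generating set of size $p+1$ whose Cayley graph has girth at least $5$, and has all its adjacency eigenvalues, apart from the simple eigenvalue $p+1$, in the interval $[-2\sqrt p,2\sqrt p\,]$.
\end{theorem}

Fix such primes with $p\geq6000^2$ and $n\geq10g^4$, where $g=p+1$. The group $\mathrm{PSL}_2(\mathbb F_n)$ acts on the space of rational-valued functions with sum zero on the projective line over $\mathbb F_n$. This representation has dimension $n$, and it is irreducible over $\C$ because the action on the line is doubly transitive. Its character has modulus at most $1$ at each non-identity element, since such an element fixes at most two points. Let
$$r_1,\dots,r_g\in M_n(\Q)$$
be the images of the generators, and give $\C^n$ an inner product which makes them unitary. The conjugation action on matrices of trace zero has no non-zero invariant vector, so Theorem~\ref{lps} gives the Hilbert--Schmidt estimate
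\begin{equation}\label{gap}
\Bigl\Vert\frac1g\sum_{\alpha=1}^gr_\alpha yr_\alpha^*\Bigr\Vert_2\leq\frac{\Vert y\Vert_2}{3000}\qquad(y\in M_n(\C),\ \Tr y=0).
\end{equation}

The proof of the next lemma combines operator scaling, as in \cite{Gu}, with a moment estimate. Scaling is used in a similar way to bound ranks from below in \cite{BDWY}.

\begin{lemma}\label{rank}
Let $Z_1,\dots,Z_g\in M_m(\C)$ have an invertible linear combination. Then
$$\rk\Bigl(\sum_{\alpha=1}^gr_\alpha\otimes Z_\alpha\Bigr)\geq\frac{nm}3.$$
In particular, $r_1,\dots,r_g$ are linearly independent, and each non-zero matrix in their span has rank at least $n/3$.
\end{lemma}

\begin{proof}
Consider the closure of the set of tuples $(PZ_\alpha Q)_\alpha$ with $P,Q\in\mathrm{SL}_m(\C)$. The determinant of the given linear combination is constant on it, so it does not contain $0$. Replace $(Z_\alpha)$ by a tuple in this closure which minimizes $\sum\Vert Z_\alpha\Vert_2^2$. This cannot increase the rank of $T=\sum r_\alpha\otimes Z_\alpha$. Differentiating along $\exp(\epsilon H)$, for self-adjoint $H$ of trace zero, shows that $\sum Z_\alpha Z_\alpha^*$ and $\sum Z_\alpha^*Z_\alpha$ are scalar. After rescaling, both are equal to $1$, and then $\Vert Z_\alpha\Vert\leq1$ for each $\alpha$.

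The bound on the character gives $\tr(T^*T)\geq1-g^2/n\geq0.9$. Also
$$\tr\bigl((T^*T)^2\bigr)=\sum_{\alpha,\beta,\gamma,\delta}\tr(r_\alpha^*r_\beta r_\gamma^*r_\delta)\,\tr(Z_\alpha^*Z_\beta Z_\gamma^*Z_\delta).$$
The terms with $\alpha=\beta$ and $\gamma=\delta$ add up to $1$, as do those with $\beta=\gamma$ and $\alpha=\delta$, and the terms of both kinds are non-negative. As the girth is at least $5$, every other term involves a non-identity group element, and so has modulus at most $1/n$. Hence $\tr((T^*T)^2)\leq2.1$. By the Cauchy--Schwarz inequality,
$$\frac{\rk T}{nm}\geq\frac{(\tr T^*T)^2}{\tr((T^*T)^2)}\geq\frac{0.81}{2.1}>\frac13.$$
The last assertion is the case $m=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\noindent
The plan is to build two division algebras. Over the first, the matrices $r_1,r_2,\dots,r_g$ can be simultaneously compressed to $I_{2q},0,\dots,0$. Over the second, some matrix $r_1+z_2r_2+\dots+z_gr_g$ has rank at most $q$. In the tensor product, the identity matrix $I_{2q}$ then factors through a free module of rank $q$.

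Neither system of equations can be solved in complex matrices. The main point is that a strong form of the \emph{absence} of matrix solutions to one system yields a solution of the \emph{other} system in a division algebra.

Let $M$ be a finite-dimensional vector space over $k$. For $e\in(M^*)^n$ and $f\in M^n$, set
$$\langle e,f\rangle=\bigl(e_i(f_j)\bigr)_{i,j}\in M_n(k).$$
This matrix has rank at most $\dim M$. We call a subspace $R$ of $M_n(k)$ \textit{$t$-admissible} if there do not exist a space $M\neq0$ and $t$-thick subspaces $E\subset(M^*)^n$ and $F\subset M^n$ such that $\langle e,f\rangle\in R$ for all $e\in E$ and $f\in F$. This property passes to subspaces of $R$ and to larger values of $t$.

Part (ii) of the next lemma is a version, with multiplicities, of the construction of dimension expanders by Lubotzky and Zelmanov \cite{LZ}.

\begin{lemma}\label{admissible}
Let $k$ be algebraically closed of characteristic zero. Then:
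\begin{enumerate}
\item[\rm(i)] the space $\spn_k\{r_1,\dots,r_g\}$ is $(6/n)$-admissible, and its non-zero elements have rank at least $n/3$;
\item[\rm(ii)] the space $\{w\in M_n(k):\sum_{i,j}(r_\alpha)_{ij}w_{ij}=0\text{ for }1\leq\alpha\leq g\}$ is $(n/200)$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrices $r_\alpha$ are rational, so for each value of $\dim M$ the assertions are first-order statements about the field. By the Lefschetz principle we may take $k=\C$. The assertion about ranks is then part of Lemma \ref{rank}. In each case, assume towards a contradiction that $M$, $E$ and $F$ witness the failure of $t$-admissibility, and put $m=\dim M$.

(i) Write $\langle e,f\rangle=\sum_\alpha Z_\alpha(e,f)r_\alpha$, where the $Z_\alpha$ are bilinear forms on $E\times F$. Choosing bases $(e^a)$ and $(f^b)$, we regard them as matrices. The matrix $T=\sum r_\alpha\otimes Z_\alpha$ has entries $e^a_i(f^b_j)$, so $\rk T\leq m$.

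Let $Z$ have maximal rank $\nu$ in the span of the $Z_\alpha$. Its left and right kernels $E'\subset E$ and $F'\subset F$ have codimension $\nu$. Each $Z_\alpha$ vanishes on $E'\times F'$, since otherwise $Z+\epsilon Z_\alpha$ would have a non-zero minor of order $\nu+1$ for small $\epsilon\neq0$. So $\langle E',F'\rangle=0$. Let $N\subset M$ be spanned by the coordinates of the elements of $F'$. Then $F'\subset F_N$ and $E'\subset E_{N^\perp}$, so thickness gives
$$\nu\geq t(m-\dim N)\qquad\text{and}\qquad\nu\geq t\dim N.$$
At least one of these is strict because $M\neq0$. Hence $\nu>tm/2=3m/n$. Applying Lemma~\ref{rank} to the submatrices of the $Z_\alpha$ corresponding to an invertible $\nu\times\nu$ submatrix of $Z$, we obtain $\rk T\geq n\nu/3>m$, a contradiction.

(ii) Choose an inner product on $M$ by Lemma \ref{scaling}. Let $P$ be the orthogonal projection onto $F$, and let $Q$ be the projection onto the orthogonal complement of $\sum_\alpha(r_\alpha\otimes1)F$. Regarded as a space of functionals on $\C^n\otimes M$, the space $E$ annihilates this sum, so $\Tr Q\geq\dim E>tm$. Write $P=n^{-1}(1\otimes h)+P_0$, where $h=(\Tr\otimes\mathrm{id})(P)\geq t1_M$. Then $(\Tr\otimes\mathrm{id})(P_0)=0$ and $\Vert P_0\Vert_2\leq\Vert P\Vert_2\leq\sqrt{nm}$. By \eqref{gap},
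$$0=\frac1g\sum_\alpha\Tr\bigl(Q(r_\alpha\otimes1)P(r_\alpha^*\otimes1)\bigr)\geq\frac tn\Tr Q-\frac{\sqrt{nm\Tr Q}}{3000}.$$
Thus $1/3000\geq(t/n)^{3/2}=200^{-3/2}$, which is false.
\end{proof}

We now come to the construction of division algebras. Until the end of Corollary \ref{existence}, the field $k$ and the number $n$ are arbitrary. Let $R$ be a proper $t$-admissible subspace of $M_n(k)$, and let $q\geq4t$ be an integer. Put $V=M_n(k)/R$, and write $[e,f]$ for the class of $\langle e,f\rangle$ in $V$.

We regard a matrix over $V$ as a bilinear map $x\colon X\times Y\to V$, where $X$ and $Y$ are finite-dimensional. A \textit{factorization} of $x$ consists of subspaces $X'\subset X$ and $Y'\subset Y$, a finite-dimensional space $M$, $t$-thin subspaces $E\subset(M^*)^n$ and $F\subset M^n$, and linear maps $\varphi\colon X'\to(M^*)^n$ and $\psi\colon Y'\to M^n$, such that
\begin{gather*}
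[E,F]=[E,\psi(Y')]=[\varphi(X'),F]=0,\\
x(\xi,\eta)=[\varphi(\xi),\psi(\eta)]\qquad(\xi\in X',\ \eta\in Y').
\end{gather*}
Its \textit{cost} is the integer
$$\dim X/X'+\dim Y/Y'+q\dim M-\dim E-\dim F.$$
Since $E$ and $F$ are thin, the cost is at least
\begin{equation}\label{lower}
\dim X/X'+\dim Y/Y'+\tfrac12q\dim M.
\end{equation}
There is always a factorization with $X'=0$ and $M=0$. We define $\rho(x)$ to be the least cost of a factorization of $x$.

This definition is modelled on Cohn's inner rank and on the monads used in the theory of vector bundles. To see where it comes from, let $\varepsilon_{ij}$ denote the matrix units, and imagine a linear map from $V$ to a division algebra $D$ which sends the class of $\varepsilon_{ij}$ to $a_i'a_j$, where $a_i'$ is a row and $a_j$ is a column of length $q$. The restriction of $x$ to $X'\times Y'$ would then factor through the homology of a complex $F\otimes D\to M\otimes D^q\to E^*\otimes D$, whose expected dimension is $q\dim M-\dim E-\dim F$.

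\begin{lemma}\label{key}
The function $\rho$ satisfies {\rm(R1)--(R4)}.
\end{lemma}

\begin{proof}
A factorization can be pulled back along linear maps into $X$ and $Y$ without raising its cost, which gives (R1). A factorization of a restriction of $x$ is also a factorization of $x$, with the cost raised by the two codimensions, which gives (R2). A zero matrix has a factorization of cost $0$, and by \eqref{lower} no other matrix does. Together with (R2), this gives (R4). By Lemma~\ref{HN}(i) we can form direct sums of factorizations, which gives the first inequality in (R3).

For the second inequality, let $w=\left(\begin{smallmatrix}x&0\\z&y\end{smallmatrix}\right)\colon X\times Y\to V$. Let $X_0\subset X$ correspond to the first block of rows, and $Y_0\subset Y$ to the second block of columns. Then $w(X_0,Y_0)=0$, and $w$ induces $x$ on $X_0\times Y/Y_0$ and $y$ on $X/X_0\times Y_0$. Take a factorization of $w$ of least cost, with notation as above, and put $X_1=X_0\cap X'$ and $Y_1=Y_0\cap Y'$. By (R1) and (R2),
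\begin{align*}
\rho(x)&\leq\rho(w|_{X_1\times Y'})+\dim X_0/X_1+\dim Y/(Y'+Y_0),\\
\rho(y)&\leq\rho(w|_{X'\times Y_1})+\dim X/(X'+X_0)+\dim Y_0/Y_1.
\end{align*}
The four dimensions here add up to $\dim X/X'+\dim Y/Y'$. It therefore suffices to prove that
\begin{equation}\label{goal}
\rho(w|_{X_1\times Y'})+\rho(w|_{X'\times Y_1})\leq q\dim M-\dim E-\dim F.
\end{equation}

Set $G=E+\varphi(X_1)$ and $H=F+\psi(Y_1)$. Since $w(X_1,Y_1)=0$, we have $[G,H]=0$. By Lemma \ref{HN}(ii), choose $N\subset M$ and $L\subset M^*$ such that $H_N$ and $G_L$ are thick over $N$ and $L$, while $H/H_N$ and $G/G_L$ are thin over $M/N$ and $M^*/L$, respectively.

We claim that the image $G|_N$ of $G$ in $(N^*)^n$ is thin. By Lemma \ref{HN}(ii), it is enough to show that $B=0$ whenever $B\subset N^*$ and $(G|_N)_B$ is thick over $B$. The image of $H_N$ under the surjection $N\to B^*$ is thick over $B^*$, and its pairing with $(G|_N)_B$ takes values in $R$. Admissibility gives $B=0$, which proves the claim.

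The image of $G_L$ in $(N^*)^n$ is thick over $L|_N$. By the claim it is also thin over $L|_N$, so $L|_N=0$. That is,
\begin{equation}\label{perp}
L\subset N^\perp\qquad\text{and}\qquad N\subset L^\perp.
\end{equation}

Let $Y''=\{\eta\in Y_1:\psi(\eta)\in F+N^n\}$, and choose a linear map $\psi''\colon Y''\to N^n$ such that $\psi''(\eta)-\psi(\eta)\in F$ for all $\eta\in Y''$. Consider the subspaces $X'$ and $Y''$, the space $N$, the thin spaces $G|_N$ and $F_N$, and the maps $\xi\mapsto\varphi(\xi)|_N$ and $\psi''$. These form a factorization of $w|_{X'\times Y_1}$. Indeed, $[G,F_N]=[G,\psi''(Y'')]=0$ because $F_N$ and $\psi''(Y'')$ lie in $H$, and the other two conditions follow from $[\varphi(X'),F]=0$. Moreover,
$$\dim Y_1/Y''=\dim\,(H+N^n)/(F+N^n)=\dim H/H_N-\dim F/F_N,$$
and $G|_N\cong G/G_{N^\perp}$. Computing the cost, we find that
$$\rho(w|_{X'\times Y_1})\leq\dim H/H_N-\dim G/G_{N^\perp}+q\dim N-\dim F.$$
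Interchanging rows with columns and $M$ with $M^*$ replaces $R$ by its transpose, which is again admissible. So the same argument gives
$$\rho(w|_{X_1\times Y'})\leq\dim G/G_L-\dim H/H_{L^\perp}+q\dim L-\dim E.$$
In view of \eqref{perp}, the sum of these two upper bounds is
$$\dim H_{L^\perp}/H_N+\dim G_{N^\perp}/G_L+q(\dim N+\dim L)-\dim E-\dim F.$$
Since $H/H_N$ and $G/G_L$ are thin, each of the first two terms is at most $t(\dim M-\dim N-\dim L)$. As $2t\leq q$, this proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{existence}
There are a division $k$-algebra $D$ and a linear map $\theta\colon M_n(k)\to D$ with kernel $R$ which have the following properties.
\begin{enumerate}
\item[\rm(i)] The $n\times n$ matrix $(\theta(\varepsilon_{ij}))$ has rank at most $q$.
\item[\rm(ii)] Let $w_{lm}\in M_n(k)$ for $1\leq l,m\leq s$. Suppose that, for all non-zero $\xi,\eta\in k^s$, every element of $\sum_{l,m}\xi_l\eta_mw_{lm}+R$ has rank at least $2s$. Then the $s\times s$ matrix $(\theta(w_{lm}))$ is invertible.
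\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemmas \ref{linear} and \ref{key}, and compose with the quotient map onto $V$. The kernel is $R$ by (R4). The matrix $(\varepsilon_{ij}+R)$ has a factorization of cost $q$, with $M=k$, $E=F=0$, and $\varphi,\psi$ the identity maps on $k^n$. This proves (i).

For (ii), suppose that $(w_{lm}+R)$ has a factorization of cost less than $s$. By \eqref{lower}, $\dim M<2s$, and there are non-zero $\xi\in X'$ and $\eta\in Y'$. Then $\langle\varphi(\xi),\psi(\eta)\rangle$ lies in $\sum\xi_l\eta_mw_{lm}+R$ and has rank less than $2s$, contrary to the hypothesis.
\end{proof}

We return to the number $n$ and the matrices $r_\alpha$ fixed in Section 2, and from now on we put $q=\lceil n/50\rceil$. Note that $2q\leq n/24$.

\begin{lemma}\label{equations}
Let $K$ be an algebraically closed field of characteristic zero. There are division $K$-algebras $D_1$ and $D_2$ with the following properties.
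\begin{enumerate}
\item[\rm(i)] There are matrices $a'$ and $a$ over $D_1$, of sizes $2q\times n$ and $n\times2q$, such that $a'r_1a=I_{2q}$ and $a'r_\alpha a=0$ for $2\leq\alpha\leq g$.
\item[\rm(ii)] There are $z_2,\dots,z_g\in D_2$ and matrices $b'$ and $b$ over $D_2$, of sizes $n\times q$ and $q\times n$, such that $r_1+z_2r_2+\dots+z_gr_g=b'b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $s=2q$. Let $R\subset M_{sn}(K)$ consist of the $s\times s$ block matrices whose blocks all lie in $\spn\{r_2,\dots,r_g\}$. We show that $R$ is $\frac14$-admissible. Suppose that $E\subset((M^*)^n)^s$ and $F\subset(M^n)^s$ are $\frac14$-thick and pair into $R$. Let $\widetilde E\subset(M^*)^n$ and $\widetilde F\subset M^n$ be the sums of their $s$ coordinate projections. Since $F\subset\widetilde F^s$, we have $\dim F/F_N\leq s\dim\widetilde F/\widetilde F_N$ for every $N$. So $\widetilde F$ is $(1/(4s))$-thick, and likewise for $\widetilde E$. These spaces pair into $\spn\{r_2,\dots,r_g\}$, and $1/(4s)\geq6/n$. Hence $M=0$ by Lemma \ref{admissible}(i).

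Apply Corollary \ref{existence}, with $sn$ in place of $n$ and $1$ in place of $q$, to obtain a map $\theta\colon M_s(K)\otimes M_n(K)\to D_1$. A matrix of rank at most one over a division ring is a column times a row, so we may write $\theta(\varepsilon_{lm}\otimes\varepsilon_{ij})=a'_{li}a_{jm}$. Thus
$$\theta(\varepsilon_{lm}\otimes r)=(a'ra)_{lm}\qquad(r\in M_n(K)).$$
In particular $a'r_\alpha a=0$ for $\alpha\geq2$. Let $w_{lm}=\varepsilon_{lm}\otimes r_1$. For non-zero $\xi$ and $\eta$, each element of $\sum\xi_l\eta_mw_{lm}+R$ has a block which is a non-zero combination of $r_1,\dots,r_g$, so its rank is at least $n/3\geq2s$. By Corollary \ref{existence}(ii), $a'r_1a$ is invertible. Now replace $a'$ by $(a'r_1a)^{-1}a'$.

(ii) Apply Corollary \ref{existence} to the space in Lemma \ref{admissible}(ii), to obtain $\theta\colon M_n(K)\to D_2$. Since that space is exactly the kernel of $\theta$, we have $\theta(\varepsilon_{ij})=\sum_\alpha z_\alpha(r_\alpha)_{ij}$ for some linearly independent $z_1,\dots,z_g\in D_2$. So $\sum z_\alpha r_\alpha$ has rank at most $q$. Multiplying on the left by $z_1^{-1}$ gives the result.
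\end{proof}

Let $S$ be a ring containing commuting unital copies of $D_1$ and $D_2$. Since the $r_\alpha$ are rational, the following calculation is valid over $S$:
\begin{equation}\label{identity}
(a'b')(ba)=a'r_1a+\sum_{\alpha=2}^gz_\alpha\,a'r_\alpha a=I_{2q}.
\end{equation}
Here $a'b'$ has size $2q\times q$ and $ba$ has size $q\times2q$. Dividing each into two square blocks, we see that $M_q(S)$ is properly infinite.

To pass from $M_q(S)$ to $S$ we shall adjoin zero divisors. The idea of obtaining them from quaternion algebras which become related over a product of curves is taken from Rowen and Saltman \cite{RS}. We need a version which is compatible with $D_1$ and $D_2$.

\begin{lemma}\label{zerodivisors}
Let $k$ be a field of characteristic zero which is not algebraic over $\Q$, let $K$ be its algebraic closure, and let $D_1$ and $D_2$ be division $K$-algebras. Then there are division $k$-algebras $\widetilde D_1$ and $\widetilde D_2$, containing $D_1$ and $D_2$ as unital subrings, and elements $c\neq0$ and $v_1,\dots,v_q,w_1,\dots,w_q$ of $\widetilde D_1\otimes_k\widetilde D_2$, such that $c$ commutes with $D_1\otimes1$ and $1\otimes D_2$, and
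$$v_iw_l=\delta_{il}c\qquad(1\leq i,l\leq q).$$
\end{lemma}

The inclusions in this lemma need not be $k$-linear. This does not affect \eqref{identity}.

\begin{proof}
Choose $j\in\N$ with $2^j\geq q$. Form the iterated skew Laurent series division ring over $D_1$ in variables $\xi_1,\dots,\xi_{2j}$ which commute with $D_1$, where $\xi_{2l-1}\xi_{2l}=-\xi_{2l}\xi_{2l-1}$ and all other pairs of variables commute. Let $\widetilde D_1$ be the division ring of Puiseux series over it in a central variable $\tau$. Define $\widetilde D_2$ from $D_2$ in the same way, with variables $\eta_1,\dots,\eta_{2j}$. The elements $x_i=\xi_i^2$ and $y_i=\eta_i^2$ are central. The centre of each ring also contains the field $\Omega$ of Puiseux series in $\tau$ over $K$, which is algebraically closed.

Any transcendental element of $k$ is sent to $\tau$ by some embedding $k\to\Omega$. Indeed, extend it to a transcendence basis of $k$ over $\Q$, send the other basis elements to themselves in $K\subset\Omega$, and use the fact that $\Omega$ is algebraically closed. Fix a transcendental $\lambda\in k$. We make $\widetilde D_1$ into a $k$-algebra by an embedding with $\lambda\mapsto\tau$, and $\widetilde D_2$ into a $k$-algebra by an embedding with $1-4\lambda\mapsto\tau$. The binomial series provides central elements $u_i\in K((x_i))[[\tau]]\subset\widetilde D_1$ and $u_i'\in K((y_i))[[\tau]]\subset\widetilde D_2$ such that
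$$u_i^2=1+x_i+\lambda x_i^{-1},\qquad(u_i')^2=-2+y_i+(1-4\lambda)y_i^{-1}.$$
Let $k_1=k(x_i,u_i:1\leq i\leq2j)$ and $k_2=k(y_i,u_i':1\leq i\leq2j)$. Direct expansion shows that, in $Z=k_1\otimes_kk_2$,
\begin{equation}\label{isotropic}
(2x_i+1-y_i)^2-x_i(2u_i)^2-y_i(u_i')^2+4x_iy_i=0.
\end{equation}

Write $(x,y)$ for the quaternion algebra with anticommuting generators whose squares are $x$ and $y$. The $k_1$-algebra $C_1$ generated by the $\xi_i$ is $\bigotimes_{l=1}^j(x_{2l-1},x_{2l})$, because this tensor product is simple. Likewise, the $k_2$-algebra $C_2$ generated by the $\eta_i$ is $\bigotimes_{l=1}^j(y_{2l-1},y_{2l})$. The algebra $C=C_1\otimes_kC_2$ commutes with $D_1\otimes1$ and $1\otimes D_2$, and is free as a $Z$-module. The ring $Z$ is reduced and Noetherian, so its total ring of fractions $Z'$ is a finite product of fields, and $C$ embeds in $C\otimes_ZZ'$.

Over each of these fields, \eqref{isotropic} says that the norm form of $(x_i,y_i)$ is isotropic, so $(x_i,y_i)$ splits. The Brauer class of a quaternion algebra is symmetric and multiplicative in each variable. Comparing Brauer classes and dimensions, we obtain
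$$(x_{2l-1},x_{2l})\otimes(y_{2l-1},y_{2l})\cong M_2\bigl((x_{2l-1}y_{2l},\,x_{2l}y_{2l-1})\bigr).$$
Hence $C\otimes_ZZ'$ contains a unital system of $2^j\times2^j$ matrix units $(e_{il})$. Choose $z\in Z$, not a zero divisor, such that $ze_{il}\in C$ for all $i$ and $l$. Then $v_i=ze_{1i}$, $w_i=ze_{i1}$ and $c=z^2e_{11}$ have the required properties.
\end{proof}

The two results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be the algebraic closure of $k$, and take $D_1$ and $D_2$ from Lemma~\ref{equations}. By Lemma \ref{cohn} there is a division algebra $D$ with centre $k$ which contains $D_1$, $D_2$ and $D_2^{\op}$. Let $S$ be either $D\otimes_kD$ or $D\otimes_kD^{\op}$. Then $S$ contains $D_1\otimes_kD_2$, so $M_q(S)$ is properly infinite by \eqref{identity}.

Suppose now that $k$ is not algebraic over $\Q$. We apply Lemma \ref{zerodivisors}, and choose $D$ instead to contain $\widetilde D_1$, $\widetilde D_2$ and $\widetilde D_2^{\op}$. Then \eqref{identity} still holds over $S$. By iterating it and discarding rows and columns, we obtain for each $m\in\N$ a factorization $I_m=UW$, where $U$ has size $m\times q$, $W$ has size $q\times m$, and all the entries lie in the subring generated by $D_1\otimes1$ and $1\otimes D_2$. These entries commute with $c$. Let $v$ be the column $(v_i)$ and $w$ the row $(w_i)$. Then
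$$cI_m=U(cI_q)W=(Uv)(wW),$$
so $cI_m$ is a column times a row.

Since $D$ has centre $k$, the algebra $S$ is simple. So $1=\sum_{i=1}^mf_ich_i$ for some $m\in\N$ and $f_i,h_i\in S$. Thus $I_2=P(cI_{2m})Q$ for suitable matrices $P$ and $Q$ over $S$, and therefore $I_2$ is a column times a row. This says that $S$ is properly infinite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sofic}]
Apply Lemma \ref{equations} with $K=\C$, and embed $D_1$ and $D_2$ in one complex division algebra by Lemma \ref{cohn}. Let $B$ be the unital subalgebra generated by the $z_\alpha$ and the entries of $a$, $a'$, $b$ and $b'$.

Suppose that $B$ has a unital homomorphism into a rank ultraproduct. Lifting the equation in Lemma \ref{equations}(ii), we find $m\in\N$ and $Z_2,\dots,Z_g\in M_m(\C)$ such that
$$\rk\Bigl(r_1\otimes I_m+\sum_{\alpha=2}^gr_\alpha\otimes Z_\alpha\Bigr)\leq(q+1)m<\frac{nm}3.$$
This contradicts Lemma \ref{rank}.

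Suppose that $B$ has a unital homomorphism into the algebra $\mathcal U(\mathcal M)$ of operators affiliated with a non-zero finite von Neumann algebra $\mathcal M$. The algebra $\mathcal U(\mathcal M\,\overline\otimes\,\mathcal M)$ is stably finite, and it contains two commuting unital copies of $\mathcal U(\mathcal M)$. Take the images of $a$ and $a'$ in the first copy, and those of $b$, $b'$ and the $z_\alpha$ in the second. Then \eqref{identity} holds over $\mathcal U(\mathcal M\,\overline\otimes\,\mathcal M)$, which contradicts stable finiteness.
\end{proof}

\end{document}
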